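# Explosive first-passage percolation above six dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** First-passage percolation explodes if it reaches infinitely many vertices in finite time. For branching processes with power-law offspring, explosion is decided by an integral test. We prove that the same test decides explosion on $\mathbb Z^d$, for every weight distribution, in the nearest-neighbour model with $d\ge 11$ and in sufficiently spread-out models with $d\ge7$. The difficult case is the critical one, where an edge has weight zero with probability $p_c$. There we also determine the growth of passage times. In the explosive case, the passage time between two distant vertices converges in law to the sum of two independent explosion times. In the conservative case we find its asymptotics with the exact constant. For critical Bernoulli weights it equals $2\log\log|x|/\log\kappa$ up to tight fluctuations, where $\kappa=2$ for $d\ge8$ and $\kappa=3/2$ for $d=7$. The test also holds on a large class of nonamenable graphs.

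## 1. Introduction and model

### 1.1. Introduction

Komjáthy [26] developed the theory of explosive Crump–Mode–Jagers branching processes as a tool for studying spreading on graphs. Building on Amini, Devroye, Griffiths and Olver [4], she obtained the following test [26, Lemma 5.8]. Suppose the offspring number $X$ satisfies $x^{-1+\delta}\le \mathbb P(X>x)\le x^{-\delta}$ for some $\delta>0$ and all large $x$, and the birth-times are i.i.d. with distribution function $H$. Then the process explodes if and only if
$$\int_1^\infty H^{(-1)}(e^{-u})\,\frac{du}{u}<\infty. \tag{1.1}$$
This test has since been carried over to configuration models [1, 7, 8] and to spatial random graphs [27]. In those models explosion is produced by vertices of very large degree.

On a graph of bounded degree, explosion requires edges of weight zero, and the question is delicate only when these edges are exactly critical. On a tree one can collapse the zero-weight clusters and obtain a branching process with infinite mean offspring [26, Theorem 3.1]. This case was solved by Bramson [13] and by Dekking and Host [18], and the answer is again (1.1). See [3] for critical Crump–Mode–Jagers processes and [11] for the configuration model.

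On lattices the problem is known as *critical first-passage percolation*; see [6] for a survey. It is well understood in the plane. Bernoulli passage times grow logarithmically [15], and Zhang [30] found both explosive and conservative critical weights. Damron, Lam and Wang [17] proved that a critical weight distribution $F$ on $\mathbb Z^2$ is explosive if and only if $\sum_kF^{(-1)}(\frac12+2^{-k})<\infty$. This is a much stronger requirement than (1.1). For $d\ge3$, L. Chayes [16] showed that Bernoulli passage times grow more slowly than any power of the distance. As far as we know, neither an explosion criterion nor the order of growth has been established in any dimension $d\ge3$.

We settle both questions in high dimensions, where critical clusters take over the role of the vertices of large degree. Heuristically, a critical cluster of radius $D$ offers $D^{\min(4,d-4)}$ almost independent exits. The cluster behind each exit has radius $D'$ with probability about $(D')^{-2}$. One edge of positive weight should therefore lead from scale $D$ to scale $D^\kappa$, where
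$$\kappa:=\min\Big\{2,\frac{d-4}{2}\Big\}. \tag{1.2}$$
Note that $\kappa>1$ exactly when $d>6$.

There is no branching property to support this picture, since each new cluster must grow in the complement of everything explored before. We replace it by an exponential bound on the probability that two sets are not connected. The bound is unaffected by the shape of the explored region, and it survives a severe thinning of the exits.

### 1.2. Summary of results

Section 2 states the results for lattices.

1) The test (1.1), applied to the quantiles of the weights just above level $p_c$, is necessary and sufficient for explosion (Theorem 2.1).

2) In the conservative critical case, the time to reach $n$ vertices is almost surely asymptotic to the same integral, truncated at $\log n$ and divided by $\log\kappa$ (Theorem 2.2).

3) The passage time between two distant vertices has a limit law in the explosive case, and is asymptotically twice the one-sided time otherwise (Theorem 2.3).

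Section 3 proves the lower bounds on passage times. Section 4 contains the connection estimate, and Section 5 uses it to construct fast paths. Section 6 joins two such paths. Section 7 treats nonamenable graphs, and Section 8 gives examples.

### 1.3. Open problems

Dimensions $3\le d\le6$ remain open, and we do not expect (1.1) to be the answer for $d<6$. Our proofs apply to the nearest-neighbour model with $7\le d\le10$ as soon as (P1)–(P3) below are known there. We do not obtain a limit law for the fluctuations in the conservative case, nor the number of edges on an optimal path.

### 1.4. The model

Let $G$ be an infinite connected vertex-transitive graph of finite degree $\Delta$, with root $0$ and critical bond percolation parameter $p_c<1$. The edges carry i.i.d. weights $\sigma_e\in[0,\infty)$ with distribution function $F$. We write $T(A,A')$ for the infimum of the total weights of paths from $A$ to $A'$, and set
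$$\mathcal D(t):=\{x:T(0,x)\le t\},\qquad \tau^n:=\inf\{t:|\mathcal D(t)|\ge n\},\qquad V:=\lim_{n\to\infty}\tau^n .$$
The *explosion time* $V$ is denoted by $V_x$ when the process starts from $x$. The process is *explosive* if $V<\infty$ a.s., and *conservative* if $V=\infty$ a.s.

Let $F^{(-1)}(y):=\inf\{t:F(t)\ge y\}$. We realise $\sigma_e=F^{(-1)}(U_e)$ with i.i.d. uniform *labels* $U_e$. An edge is *open* if $U_e\le p_c$. When $F(0)=p_c$, the open edges are exactly those of weight zero. We write $\leftrightarrow$ for connection by open edges, $\mathcal C(x)$ for the open cluster of $x$, and $g(x,y):=\mathbb P(x\leftrightarrow y)$. The set of edges with exactly one endpoint in $A$ is $\partial A$. Finally,
$$a(u):=F^{(-1)}\big(p_c+(1-p_c)e^{-u}\big),\qquad a_\infty:=\lim_{u\to\infty}a(u),\qquad I(n):=\int_1^{\log n}a(u)\frac{du}{u}.$$
The function $a$ is finite and non-increasing on $(0,\infty)$.

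On $\mathbb Z^d$, let $|x|$ be the maximum norm, $\langle x\rangle:=\max\{|x|,1\}$ and $\Lambda(r):=\{x:|x|\le r\}$. A *high-dimensional lattice* is one of the following graphs:

- the nearest-neighbour lattice with $d\ge11$, for which we put $L:=1$;
- $\mathbb Z^d$ with $d\ge7$ and edges between all pairs with $0<|x-y|\le L$, where $L$ is sufficiently large.

The following facts are known for these graphs.

**(P1)** $c\langle x-y\rangle^{2-d}\le g(x,y)\le C\langle x-y\rangle^{2-d}$, see [19, 21, 22].

**(P2)** $\mathbb P(|\mathcal C(0)|\ge n)\le Cn^{-1/2}$. This follows from (P1) by [9].

**(P3)** For percolation with parameter $p\in(p_c/2,p_c]$ and $r\ge1$,
$$\mathbb P_p(0\leftrightarrow\Lambda(r)^c)\le Cr^{-2}\exp\big(-cr\sqrt{p_c-p}\big),$$
see [28] for $p=p_c$ and [25] in general. We need (P3) only for $d=7$.

We also use the Harris and BK inequalities and the tree-graph bound [2]
$$\mathbb P(x\leftrightarrow y,\ x\leftrightarrow y')\le\sum_zg(x,z)g(z,y)g(z,y'). \tag{1.3}$$
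The constants $c,C$ are positive and may change from line to line. In almost sure statements, $O(1)$ denotes a sequence bounded by a finite random variable.

**Lemma 1.1 (Optimal rays).** *If $V<\infty$, there is an infinite self-avoiding path from $0$ of total weight $V$. On a lattice, $\tau^n\le T(0,\Lambda(Ln)^c)\le V$.*

*Proof.* For $t>V$ the set $\mathcal D(t)$ is infinite, so $T(0,B^c)\le V$ for every finite $B\ni0$. This infimum is a minimum over finitely many self-avoiding paths. Let $B$ exhaust $G$ and extract a convergent subsequence of minimisers. The limit path has weight at most $V$, and no infinite self-avoiding path from $0$ has smaller weight. Finally, a path that leaves $\Lambda(Ln)$ visits more than $n$ vertices. ∎

**Claim 1.2.** *Let $b:(0,\infty)\to[0,\infty)$ be non-increasing, $\lambda>1$ and $w>0$. Then, uniformly in $s\ge1$,*
$$\sum_{k\ge0:\ w\lambda^k\le s}b(w\lambda^k)=\frac1{\log\lambda}\int_1^sb(u)\frac{du}u+O(1).$$

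*Proof.* The integral over $[w\lambda^k,w\lambda^{k+1}]$ lies between $b(w\lambda^{k+1})\log\lambda$ and $b(w\lambda^k)\log\lambda$. ∎

We shall also use that $I(Cn)=I(n)+O(1)$.

## 2. The integral test and its consequences

In this section $G$ is a high-dimensional lattice and $\kappa$ is given by (1.2).

**Theorem 2.1 (Integral test).** *For every weight distribution $F$, first-passage percolation is explosive if*
$$I(\infty)=\int_1^\infty F^{(-1)}\big(p_c+(1-p_c)e^{-u}\big)\frac{du}u<\infty,$$
*and conservative otherwise.*

If $F(0)=p_c$ and $H$ is the law of $\sigma_e$ given $\sigma_e>0$, then $a(u)=H^{(-1)}(e^{-u})$. So the lattice explodes exactly when the power-law branching processes of Section 1.1 with birth-time distribution $H$ do.

The next theorem gives the speed of the process. Its second part involves the condition
$$\int_1^\infty\big(a(u)-a_\infty\big)\frac{du}u<\infty. \tag{2.1}$$

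**Theorem 2.2 (Growth).** *Let $F(0)=p_c$, and let $t_n$ stand for either $\tau^n$ or $T(0,\Lambda(n)^c)$.*

*(a) If $I(\infty)=\infty$, then $t_n/I(n)\to1/\log\kappa$ a.s.*

*(b) The sequence $t_n-a_\infty\log\log n/\log\kappa$ is a.s. bounded if (2.1) holds, and tends to infinity a.s. otherwise.*

**Theorem 2.3 (Distances).** *Let $F(0)=p_c$ and $|x|\to\infty$.*

*(a) If $I(\infty)<\infty$, then a.s. $T(0,x)\le V_0+V_x$ for all $x$, and the difference tends to zero in probability. Moreover, $T(0,x)$ converges in law to the sum of two independent copies of $V$.*

*(b) If $I(\infty)=\infty$, then $T(0,x)/I(|x|)\to2/\log\kappa$ in probability.*

*(c) The family $T(0,x)-2a_\infty\log\log|x|/\log\kappa$ is tight if and only if (2.1) holds.*

These statements have the same form as those for configuration models with infinite-variance degrees [1, 7, 8], although the lattice has bounded degree and many short cycles.

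## 3. Min-summability and the lower bound

We follow the min-summability argument of [4]: a path must pay at least the smallest weight in each generation. The generations are now unions of critical clusters.

**Proposition 3.1.** *Let $F(0)=p_c$. On a high-dimensional lattice, almost surely*
$$\tau^n\ge I(n)/\log\kappa-O(1).$$
*The same holds with $\kappa=2$ on every transitive graph satisfying (P2).*

Let $R_0:=\mathcal C(0)$, and let $R_{k+1}$ be the union of $R_k$ and the open clusters of all its neighbours. These sets are a.s. finite by (P2).

**Lemma 3.2.** *In the setting of Proposition 3.1, there is an a.s. finite $W$ with $\log|R_k|\le W\kappa^k$ for all $k$.*

*Proof for $\kappa=2$.* Given $R_0,\dots,R_k$, the edges not touching $R_k$ are unconditioned. The set $R_{k+1}\setminus R_k$ is a union of at most $\Delta|R_k|$ clusters of these edges, and the size of each is stochastically at most $|\mathcal C(0)|$. Since $\mathbf 1\{\sum_i y_i>n\}\le\sum_i\min\{y_i,n\}/n$ for $y_i\ge0$, (P2) gives
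$$\mathbb P\big(|R_{k+1}\setminus R_k|>n\mid R_0,\dots,R_k\big)\le\frac{\Delta|R_k|}{n}\,\mathbb E\min\{|\mathcal C(0)|,n\}\le C|R_k|n^{-1/2}.$$
Take $n=k^4|R_k|^2$. By Borel–Cantelli, $|R_{k+1}|\le2k^4|R_k|^2$ for all large $k$. Hence $2^{-k}\log|R_k|$ is bounded.

*Proof for $d=7$.* We first show that long clusters are rarely thin; sharper estimates of this kind appear in [14]. Let $r$ be large and $N:=r^4/(\log r)^8$. Let $\mathcal T$ be the event that the cluster of $0$ inside $\Lambda(r)$ has at most $N$ vertices and leaves $\Lambda(r/2)$. This event is decided by an exploration that examines at most $CN$ edges.

Put $\theta:=(\log r)^4/r^2$ and $p:=p_c-\theta$. Let $\mathcal L$ be the likelihood ratio of the examined edges under $p_c$ with respect to $p$. Since $\theta^2N=1$,
$$\mathbb E_p\mathcal L^2\le\Big(1+\frac{\theta^2}{p(1-p)}\Big)^{CN}\le C'.$$
By Cauchy–Schwarz and (P3),
$$\mathbb P(\mathcal T)\le C\,\mathbb P_p(0\leftrightarrow\Lambda(r/2)^c)^{1/2}\le Ce^{-c(\log r)^2}.$$

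Now let $r':=r^{3/2}(\log r)^5$ and suppose $\Lambda(r)\leftrightarrow\Lambda(r')^c$. Either a translate of $\mathcal T$ occurs at some vertex of $\Lambda(r)$, or more than $N$ vertices of $\Lambda(2r)$ are connected to $\Lambda(r')^c$. Markov's inequality and (P3) at $p_c$ give
$$\mathbb P\big(\Lambda(r)\leftrightarrow\Lambda(r')^c\big)\le Cr^7e^{-c(\log r)^2}+\frac{Cr^7}{N(r')^2}\le\frac C{(\log r)^2}. \tag{3.1}$$

Fix a large $r_0$ and define $r_{k+1}:=(r_k+L)^{3/2}\log^5(r_k+L)$. Then
$$(3/2)^k\log r_0\le\log r_k\le C(r_0)(3/2)^k.$$
If $R_k\subseteq\Lambda(r_k)$ and $\Lambda(r_k+L)\not\leftrightarrow\Lambda(r_{k+1})^c$, then $R_{k+1}\subseteq\Lambda(r_{k+1})$. By (3.1), the probability that $R_k\subseteq\Lambda(r_k)$ for all $k$ tends to one as $r_0\to\infty$. ∎

*Proof of Proposition 3.1.* The edge sets $\partial R_k$ are disjoint and consist of closed edges. Given which edges are open, the labels of the closed edges are uniform on $(p_c,1)$. A union bound gives
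$$\mathbb P\Big(\min_{e\in\partial R_k}\sigma_e<a(\log|R_k|+k)\Big)\le\Delta e^{-k}.$$
Since $k\le\kappa^k$, almost surely $\min_{e\in\partial R_k}\sigma_e\ge a((W+1)\kappa^k)$ for all large $k$.

Let $k^*$ be the largest $k$ with $(W+1)\kappa^k\le\log n$. Then $|R_{k^*}|<n$, so any set of $n$ vertices contains one outside $R_{k^*}$. A path from $0$ to that vertex crosses each of $\partial R_0,\dots,\partial R_{k^*}$. Thus
$$\tau^n\ge\sum_{k\le k^*}a\big((W+1)\kappa^k\big)-O(1),$$
and Claim 1.2 completes the proof. ∎

## 4. Connecting two sparse sets

The aim of this section is an exponential bound on the probability that two sets are not connected. We begin with a version of Janson's inequality for clusters. Its proof is modelled on that of Boppana and Spencer [12].

**Lemma 4.1.** *Let $G$ be a transitive graph whose critical clusters are a.s. finite. Let $Y$ be a random set that contains the vertices independently of each other and of the labels; deterministic sets are allowed. Put $h(z):=\mathbb P(z\leftrightarrow Y)$. For distinct vertices $x_1,\dots,x_n$,*
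$$\mathbb P(\{x_1,\dots,x_n\}\not\leftrightarrow Y)\le\exp\Big(-\sum_ih(x_i)+\sum_{j<i}\sum_zg(x_i,z)g(x_j,z)h(z)\Big).$$

*Proof.* Let $\mathcal K_i:=\bigcup_{j<i}\mathcal C(x_j)$ and $E_i:=\{\mathcal K_i\cap Y=\emptyset\}$. We may assume that each $E_i$ has positive probability.

Condition on $E_i$ and on $\mathcal K_i=A$. The edges not touching $A$, and the set $Y\setminus A$, keep their original law. So the conditional probability of $x_i\leftrightarrow Y$ equals the unconditional probability that an open path from $x_i$ to $Y$ avoids $A$. An open self-avoiding path through $z\in A$ makes $x_i\leftrightarrow z$ and $z\leftrightarrow Y$ occur disjointly. The BK inequality therefore gives
$$\mathbb P(x_i\leftrightarrow Y\mid E_i,\ \mathcal K_i=A)\ge h(x_i)-\sum_{z\in A}g(x_i,z)h(z).$$
The event $E_i$ is decreasing, so by Harris' inequality
$$\mathbb P(z\in\mathcal K_i\mid E_i)\le\mathbb P(z\in\mathcal K_i)\le\sum_{j<i}g(x_j,z).$$
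Average over $A$ and insert the result in
$$\mathbb P(\{x_1,\dots,x_n\}\not\leftrightarrow Y)=\prod_{i}\big(1-\mathbb P(x_i\leftrightarrow Y\mid E_i)\big).\qquad∎$$

In the rest of this section and in Sections 5 and 6, $G$ is a high-dimensional lattice.

**Definition 4.2.** A finite set $X$ is *sparse* if $\sum_{x'\in X\setminus\{x\}}|x-x'|^{4-d}\le\delta_0$ for every $x\in X$. The constant $\delta_0>0$ is fixed in the next proof. Two sets are *$D$-separated* if $D\le|x-y|\le3dD$ for all $x$ in the first and $y$ in the second.

The kernel $|x|^{4-d}$ also governs the percolation capacity of Asselah, Schapira and Sousi [5], which describes the connection of distant sets when this is unlikely. We need the regime in which it is very likely.

**Proposition 4.3.** *If $X$ and $Y$ are sparse and $D$-separated, with $D\ge1$, then*
$$\mathbb P(X\not\leftrightarrow Y)\le\exp\big(-c\,|X|\,|Y|\,D^{2-d}\big).$$

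*Proof.* For distinct $x,x'\in X$ and $y\in Y$ we claim that
$$\sum_zg(x,z)g(x',z)g(z,y)\le C|x-x'|^{4-d}D^{2-d}. \tag{4.1}$$
If $|z-y|\ge D/2$, then $g(z,y)\le CD^{2-d}$, while (P1) gives $\sum_zg(x,z)g(x',z)\le C|x-x'|^{4-d}$. If $|z-y|<D/2$, then $g(x,z)g(x',z)\le CD^{4-2d}$, and the sum of $g(z,y)$ over such $z$ is at most $CD^2$. This second part contributes $CD^{4-d}D^{2-d}$, which suffices because $|x-x'|\le6dD$. The bound (4.1) also holds with $X$ and $Y$ interchanged.

By inclusion–exclusion, (1.3), (4.1) and the sparsity of $Y$, every $x\in X$ satisfies
$$h(x)\ge\sum_{y\in Y}g(x,y)-\sum_{y\ne y'}\mathbb P(x\leftrightarrow y,\ x\leftrightarrow y')\ge(c-C\delta_0)|Y|D^{2-d}.$$
Since $h(z)\le\sum_{y\in Y}g(z,y)$, (4.1) and the sparsity of $X$ bound the double sum in Lemma 4.1 by $C\delta_0|X||Y|D^{2-d}$. These constants do not depend on $\delta_0$, so we may fix $\delta_0$ small enough to conclude. ∎

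## 5. A generation-dependent thinning

We now construct fast paths. As in [26, Section 6], where the idea is traced to Sevast'yanov, generation $k$ may use only edges below a threshold that decreases with $k$. We let different generations use disjoint ranges of labels, so that an edge rejected earlier remains available later.

Throughout, $F(0)=p_c$ and $\lambda\in(1,\kappa)$ is fixed. Constants may depend on $\lambda$. Put
$$J_k:=\big(p_c+(1-p_c)e^{-\lambda^{k+1}},\ p_c+(1-p_c)e^{-\lambda^k}\big].$$
An edge with label in $J_k$ has weight at most $a(\lambda^k)$. The length of $J_k$ satisfies $|J_k|\ge ce^{-\lambda^k}$. We can therefore choose $\gamma_k$ with
$$ce^{-\lambda^k}\le\gamma_k\le1,\qquad 1-|J_k|\le(1-p_c)^{\gamma_k}. \tag{5.1}$$

**Definition 5.1 (Exploration).** Given a finite set $B$ and an integer $k_0\ge0$, let $S_{k_0}:=\bigcup_{x\in B}\mathcal C(x)$. Let $S_{k+1}$ be the union of $S_k$ and the open clusters of the outer endpoints of those edges of $\partial S_k$ whose labels lie in $J_k$.

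Every $y\in S_k$ satisfies
$$T(B,y)\le\sum_{i=k_0}^{k-1}a(\lambda^i). \tag{5.2}$$
Write $\pi(A,Y):=\mathbb P(A\not\leftrightarrow Y)$ for deterministic sets $A$ and $Y$.

**Lemma 5.2 (Thinning).** *(a) For every deterministic set $Y$,*
$$\mathbb P(S_{k+1}\cap Y=\emptyset\mid S_{k_0},\dots,S_k)\le\pi(S_k,Y)^{\gamma_k}.$$
*(b) Let $(S'_i)$ be the exploration started from another finite set, and let $k_0\le k'\le k$. Given $S_{k_0},\dots,S_k$ and $S'_{k_0},\dots,S'_{k'}$, the conditional probability that $T(S_k,S'_{k'})>2a(\lambda^k)$ is at most $\pi(S_k,S'_{k'})^{\gamma_k^2}$.*

*Proof.* Fix a history $S_i=A_i$ for $k_0\le i\le k$, and write $A:=A_k$. This history occurs if and only if both of the following hold:

- the exploration, run inside the subgraph induced by $A$, produces this history;
- every $e\in\partial A$ is closed, and $U_e\notin J_i$ for each $i<k$ such that $e$ touches $A_i$.

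Consequently, given the history, the labels of the edges not touching $A$ are i.i.d. uniform. The labels on $\partial A$ are independent of these and of each other, and each lies in $J_k$ with probability at least $|J_k|$.

(a) We may assume $A\cap Y=\emptyset$. Let $Z$ count the edges of $\partial A$ whose outer endpoint is joined to $Y$ by an open path avoiding $A$. The law of $Z$ is not affected by the conditioning. By considering the last exit from $A$, we see that in unconditioned percolation
$$\pi(A,Y)=\mathbb E(1-p_c)^Z.$$
If any of the $Z$ edges has its label in $J_k$, then $S_{k+1}$ meets $Y$. By (5.1) and Jensen's inequality, the conditional probability of failure is at most
$$\mathbb E(1-|J_k|)^Z\le\big(\mathbb E(1-p_c)^Z\big)^{\gamma_k}. \tag{5.3}$$

(b) We may assume that $A=S_k$ and $A'=S'_{k'}$ are disjoint. Intersecting the descriptions of the two histories shows that the conclusion of the first paragraph holds for $A\cup A'$.

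Let $f(q,q')$ be the probability that $A$ and $A'$ are not connected when edges are present independently, with probability $q$ on $\partial A$, $q'$ on $\partial A'\setminus\partial A$, and $p_c$ elsewhere. Fix the states of all edges outside one of the first two classes. Non-connection is then either impossible, or equivalent to the absence of a certain set of edges from that class. So (5.3) applies to each class in turn:
$$f(|J_k|,|J_k|)\le f(p_c,|J_k|)^{\gamma_k}\le f(p_c,p_c)^{\gamma_k^2}=\pi(A,A')^{\gamma_k^2}.$$
Declare a boundary edge present if its label is in $J_k$, and any other edge present if it is open. A minimal path of present edges from $A$ to $A'$ uses at most two boundary edges, so its weight is at most $2a(\lambda^k)$. ∎

To iterate Proposition 4.3, we must find a large sparse set inside $S_{k+1}$. We do so by making $S_{k+1}$ meet every member of a family of parallel subspaces.

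**Definition 5.3 (Frames).** Let $Q=v+\{0,\dots,D-1\}^d$ be a cube of side $D$, and put $\ell:=\lceil\log D\rceil$. The *grid* of $Q$ is $Q\cap(v+\ell\mathbb Z^d)$. For $3\le j\le d-4$, a *$j$-frame* in $Q$ is a subset of the grid that contains exactly one point for each possible value of the first $j$ coordinates.

A $j$-frame has at least $(D/\ell)^j$ points. It is sparse for large $D$, because
$$\sum_{w\in\mathbb Z^j,\ 0<|w|\le D}(\ell|w|)^{4-d}\le C\ell^{4-d}\log D\longrightarrow0\qquad(j\le d-4). \tag{5.4}$$

**Lemma 5.4.** *Let $Q$ be a cube of large side $D$, and let $3\le j\le d-4$. Suppose $S_k$ contains a sparse set $X$ that is $D$-separated from $Q$. Given the history, the probability that $S_{k+1}$ contains no $j$-frame in $Q$ is at most*
$$D^d\exp\big(-c\,\gamma_k\,|X|\,D^{2-\max(j,4)}(\log D)^{-d}\big).$$

*Proof.* Partition the grid of $Q$ according to the first $\max(j,4)$ coordinates. There are at most $D^d$ parts. Each part $Y$ is a grid of dimension $d-\max(j,4)\le d-4$. So $Y$ is sparse by (5.4), and $|Y|\ge(D/\ell)^{d-\max(j,4)}$.

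If $S_{k+1}$ meets every part, it contains a $j$-frame. Since $X\subseteq S_k$, we have $\pi(S_k,Y)\le\pi(X,Y)$. Now apply Lemma 5.2(a), Proposition 4.3 and a union bound. ∎

Let $e_d$ be the last unit vector, and define
$$j_0:=2\kappa=\min\{4,d-4\},\qquad D_k:=\Big\lceil\exp\Big(\kappa^k+\frac{\lambda^k}{\kappa-\lambda}\Big)\Big\rceil,$$
$$Q_k:=2D_ke_d+\{0,\dots,D_k-1\}^d.$$
The *exploration from $v$* is the one started at level $k_0$ from $B_v:=v+\Lambda(3D_{k_0})$. We call it *successful* if $S_k$ contains a $j_0$-frame in $v+Q_k$ for every $k\ge k_0$.

**Proposition 5.5.** *For all large $k_0$, the exploration from $v$ is successful with probability at least $1-2e^{-k_0}$.*

*Proof.* The requirement holds at $k=k_0$, since $v+Q_{k_0}\subseteq B_v$. For large $k$, the cubes $Q_k$ and $Q_{k+1}$ are $D_{k+1}$-separated. By the choice of the scales,
$$2\kappa\log D_k-2\log D_{k+1}=2\lambda^k+O(1),\qquad\log\log D_{k+1}=O(k).$$
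Suppose $S_k$ contains a $j_0$-frame $X$ in $v+Q_k$. Then $|X|\ge cD_k^{2\kappa}(\log D_k)^{-4}$. Apply Lemma 5.4 with $j=j_0\le4$, and use (5.1). The next step fails with conditional probability at most
$$D_{k+1}^d\exp\big(-e^{\lambda^k-Ck}\big)\le e^{-k}$$
for large $k$. Sum over $k\ge k_0$. ∎

*Proof of Theorems 2.1 and 2.2.* First let $F(0)=p_c$. Put
$$m(n):=\min\{k:D_k\ge n\},\qquad\Sigma(n):=\sum_{k=0}^{m(n)+d}a(\lambda^k),\qquad\rho_v:=\max_{w\in B_v}T(v,w)<\infty.$$
We have $m(n)=\log\log n/\log\kappa+O(1)$ and $\lambda^{m(n)-1}\le\log n$ for large $n$. Claim 1.2, applied to $a$ and to $a-a_\infty$, gives
$$\Sigma(n)\le\frac{I(n)}{\log\lambda}+O(1),\qquad\text{and under (2.1)}\quad\Sigma(n)=\frac{a_\infty\log\log n}{\log\kappa}+O(1). \tag{5.5}$$

The cube $Q_{m(n)}$ lies outside $\Lambda(n)$. If the exploration from $0$ is successful, (5.2) therefore yields $T(0,\Lambda(n)^c)\le\rho_0+\Sigma(n)$ for all large $n$. By Proposition 5.5, this happens for some $k_0$ almost surely. Together with Lemma 1.1 and Proposition 3.1, we obtain almost surely
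$$\frac{I(n)}{\log\kappa}-O(1)\le t_n\le\Sigma(Ln)+O(1). \tag{5.6}$$
In view of (5.5), this proves Theorem 2.1 in the critical case. Letting $\lambda\uparrow\kappa$ along a sequence gives Theorem 2.2(a). Part (b) follows from (5.5), (5.6) and
$$I(n)=a_\infty\log\log n+\int_1^{\log n}\big(a(u)-a_\infty\big)\frac{du}{u}.$$

If $F(0)>p_c$, there is a.s. an infinite cluster of zero-weight edges, so $V<\infty$. In this case $a(u)=0$ for large $u$, so $I(\infty)<\infty$.

If $F(0)<p_c$, choose $s>0$ with $F(s)<p_c$. Then $a\ge s$, so $I(\infty)=\infty$. Almost surely every infinite self-avoiding path has infinitely many edges of weight greater than $s$, so $V=\infty$ by Lemma 1.1. ∎

## 6. Distances between two vertices

Two frames of dimension $j_0$ are too thin to be joined directly when $d$ is large. We first raise the dimension of one of them, one unit per generation. Similar dimension counting is used for spanning forests [10] and random interlacements [29].

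**Proposition 6.1.** *Let $m\ge k_0$ be large and $|v-v'|\le D_m$. The probability that the explorations from $v$ and $v'$ are both successful while*
$$T(B_v,B_{v'})>2\sum_{k=k_0}^{m+d}a(\lambda^k)$$
*is at most $e^{-m}$.*

*Proof.* Write $D:=D_m$, and let $(S_k)$ and $(S'_k)$ be the two explorations. Since $\lambda<\kappa$, we have $\gamma_{m+i}\ge D^{-o(1)}$ for $0\le i\le d$. Put
$$Q^{(i)}:=v+Q_m+2iDe_d,\qquad j_i:=\min\{j_0+i,\ d-4\}.$$
Consecutive cubes $Q^{(i)}$ are $D$-separated. Since $j_i\ge3$, we have $\max(j_{i+1},4)\le j_i+1$.

Suppose $i<d$ and $S_{m+i}$ contains a $j_i$-frame in $Q^{(i)}$. This frame has at least $D^{j_i-o(1)}$ points. By Lemma 5.4, applied to the first exploration alone, $S_{m+i+1}$ contains a $j_{i+1}$-frame in $Q^{(i+1)}$ except with conditional probability $\exp(-D^{1-o(1)})$.

Outside an event of probability $\exp(-D^{1-o(1)})$, success of both explorations thus implies two things:

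- $S_{m+d}$ contains a $(d-4)$-frame $X$ in $Q^{(d)}$;
- $S'_m$ contains a $j_0$-frame $X'$ in $v'+Q_m$.

Both properties are determined by the histories of $S$ up to level $m+d$ and of $S'$ up to level $m$. The two frames are $D$-separated, and
$$|X|\,|X'|\,D^{2-d}\ge D^{(d-4)+3+(2-d)-o(1)}=D^{1-o(1)}.$$
By Lemma 5.2(b) and Proposition 4.3, $T(S_{m+d},S'_m)\le2a(\lambda^{m+d})$ except with conditional probability $\exp(-D^{1-o(1)})$. Adding the two bounds (5.2) completes the proof. ∎

*Proof of Theorem 2.3(b) and (c).* For large $|x|$, the edges touching $\Lambda(|x|/3)$ are distinct from those touching $x+\Lambda(|x|/3)$. Hence
$$T(0,x)\ge T\big(0,\Lambda(|x|/3)^c\big)+T\big(x,(x+\Lambda(|x|/3))^c\big), \tag{6.1}$$
and the two terms are independent and identically distributed. By (5.6), $T(0,x)$ is at least $2I(|x|)/\log\kappa$ minus a tight random variable.

Conversely, fix a large $k_0$ and take $m=m(|x|)$. By Propositions 5.5 and 6.1, with probability at least $1-4e^{-k_0}-o(1)$,
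$$T(0,x)\le\rho_0+\rho_x+2\Sigma(|x|).$$
The law of $\rho_x$ does not depend on $x$. Both statements now follow from (5.5), as in the proof of Theorem 2.2. ∎

For part (a) we must show that an *optimal* ray, and not just the one we constructed, can be joined to the others at no extra cost. We first produce a stationary set of small diameter.

**Lemma 6.2.** *Let $I(\infty)<\infty$ and $\delta>0$. There is a translation-equivariant function $\mathcal A\subseteq\mathbb Z^d$ of the labels such that, almost surely, $\mathcal A\neq\emptyset$ and $T(v,v')\le\delta$ for all $v,v'\in\mathcal A$.*

*Proof.* Choose $k_0$ large, with $2\sum_{k\ge k_0}a(\lambda^k)\le\delta$. Let $v\in\mathcal A$ if the exploration from $v$ is successful and all edges inside $B_v$ are open. The exploration does not depend on the edges inside $B_v$, so these two events are independent. Thus $\mathbb P(0\in\mathcal A)>0$, and $\mathcal A\neq\emptyset$ a.s. by ergodicity. The diameter bound follows from Proposition 6.1 on letting $m\to\infty$. ∎

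*Proof of Theorem 2.3(a).* We combine mass transport with sprinkling, in the spirit of Häggström and Peres [20]. Fix $\delta>0$ and $\varepsilon\in(0,1/2)$.

*Step 1: putting some edges aside.* Given the weights, mark each edge independently with probability $\varepsilon\min\{\sigma_e,1\}$. Let $\tilde\sigma$ be an independent copy of the weight field. Put $\sigma'_e:=\max\{\sigma_e,\tilde\sigma_e\}$ on marked edges and $\sigma'_e:=\sigma_e$ otherwise. Primes will refer to these new i.i.d. weights.

We have $F'(0)=p_c$ and $F'(t)-p_c\ge(F(t)-p_c)/2$, so $F'$ also passes the integral test. Given $\sigma$, a chosen optimal ray from $v$ contains a marked edge with probability at most $\varepsilon V_v$. Since $\sigma'\ge\sigma$, it follows that
$$\mathbb P(V'_v\ne V_v)\le\mathbb E\min\{1,\varepsilon V\}. \tag{6.2}$$

For $s>0$ and a Borel set $E\subseteq(s,\infty)$,
$$\mathbb P(\sigma'_e\in E)\le2\,\mathbb P(\sigma_e\in E),$$
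$$\mathbb P(\sigma_e\le s,\ \sigma'_e\in E)=\mathbb P(e\text{ marked},\ \sigma_e\le s)\,\mathbb P(\sigma_e\in E).$$
Also $\mathbb P(0<\sigma_e\le s)>0$, because $a_\infty=0$. So, given $\sigma'$, the weights $\sigma_e$ are independent, and each is at most $s$ with probability at least some $c(s)>0$.

Generate labels for $\sigma'$ using independent extra randomness, and let $\mathcal A$ be the set that Lemma 6.2 provides for these labels.

*Step 2: mass transport.* Let $\mathcal A_R:=\mathcal A+\Lambda(R)$ for an integer $R\ge1$, and let $\mathcal B(w,t):=\{y:T'(w,y)\le t\}$. We claim that almost surely
$$w\in\mathcal A_R\ \text{ and }\ |\mathcal B(w,\delta)|=\infty\quad\Longrightarrow\quad|\mathcal B(w,2\delta)\cap\mathcal A_R|=\infty. \tag{6.3}$$
Let each vertex $y$ spread a unit mass uniformly over $\mathcal B(y,\delta)\cap\mathcal A_R$, provided this set is finite and nonempty. By translation invariance, each vertex receives expected mass at most one.

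Suppose (6.3) fails at $w$, and let $N:=|\mathcal B(w,2\delta)\cap\mathcal A_R|<\infty$. Every $y\in\mathcal B(w,\delta)$ then sends at least $1/N$ to $w$, so $w$ receives infinite mass. This has probability zero.

*Step 3: sprinkling.* Fix $w$ and $R$, and suppose $\mathcal B(w,2\delta)\cap\mathcal A_R$ is infinite. Then there are infinitely many disjoint lattice paths from $\mathcal B(w,2\delta)$ to $\mathcal A$, each with at most $dR$ edges. By Step 1, given the labels of $\sigma'$, these paths have $\sigma$-weight at most $\delta$ independently, with probability bounded away from zero. So almost surely one of them does, and $T(w,\mathcal A)\le3\delta$.

Now take any vertex $v$. Choose $w$ on an optimal $\sigma'$-ray from $v$, so far out that the rest of the ray has $\sigma'$-weight at most $\delta$. Then $\mathcal B(w,\delta)$ is infinite, and $w\in\mathcal A_R$ for some $R$. By (6.3) and the previous paragraph, $T(v,\mathcal A)\le V'_v+3\delta$. Since $\mathcal A$ has diameter at most $\delta$,
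$$T(0,x)\le V'_0+V'_x+7\delta\qquad\text{a.s.}$$
Let $\varepsilon\to0$ using (6.2), and then let $\delta\to0$. This gives $T(0,x)\le V_0+V_x$ a.s.

Finally, by Lemma 1.1 and translation invariance, the two independent terms in (6.1) differ from $V_0$ and $V_x$ by quantities that tend to zero in probability. This proves the remaining assertions. ∎

## 7. Nonamenable graphs

Lemmas 4.1 and 5.2 do not use the geometry of $\mathbb Z^d$. On graphs that expand quickly, volume can take the place of frames.

**Theorem 7.1.** *Let $G$ be a transitive graph on which the matrix $g$ is a bounded operator on $\ell^2$, and suppose that*
$$cn^{-1/2}\le\mathbb P(|\mathcal C(0)|\ge n)\le Cn^{-1/2}.$$
*Then Theorem 2.1 holds on $G$, and so does Theorem 2.2 for $t_n=\tau^n$, with $\kappa=2$.*

Hutchcroft [23, 24] showed that both hypotheses hold for all nonamenable Gromov hyperbolic transitive graphs. They also hold for graphs with a nonunimodular transitive group of automorphisms, such as the product of $\mathbb Z^d$ with a regular tree of degree at least three. For regular trees the criterion is that of Bramson [13].

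*Proof.* The non-critical cases are treated as in Section 5, and Proposition 3.1 gives the lower bound. It remains to prove the upper bound in (5.6) when $F(0)=p_c$.

Let $Y$ contain each vertex independently with probability $\eta\le1/2$. By transitivity, $h(z)$ is a constant $h$, and
$$h\ge(1-e^{-1})\,\mathbb P(|\mathcal C(0)|\ge1/\eta)\ge c\sqrt\eta.$$
Given a finite set $A$, keep each of its vertices independently with probability $q:=\|g\|^{-2}$. Since $\|g\mathbf 1_A\|_2^2\le\|g\|^2|A|$, the resulting set $X=\{x_i\}$ satisfies
$$\mathbb E\Big[|X|-\sum_{j<i}\sum_zg(x_i,z)g(x_j,z)\Big]\ge q|A|-\tfrac12q^2\|g\|^2|A|=\tfrac12q|A|.$$
Choose an $X$ that attains at least this value. Lemma 4.1 then gives $\mathbb P(A\not\leftrightarrow Y)\le\exp(-c|A|\sqrt\eta)$.

Fix $\lambda\in(1,2)$ and run the exploration of Definition 5.1. Averaging Lemma 5.2(a) over $Y$ and using Jensen's inequality, we get
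$$\mathbb E\big[(1-\eta)^{|S_{k+1}|}\mid S_{k_0},\dots,S_k\big]\le\exp\big(-c\gamma_k|S_k|\sqrt\eta\big).$$
Put $N_k:=\exp\big(2^k+4\lambda^k/(2-\lambda)\big)$ and $\eta:=1/N_{k+1}$. Then $N_k\sqrt\eta=e^{2\lambda^k}$ and $(1-\eta)^{N_{k+1}}\ge1/4$. On the event $|S_k|\ge N_k$, the conditional probability of $|S_{k+1}|<N_{k+1}$ is therefore at most $4\exp(-ce^{\lambda^k})$.

Start from a finite set $B$ with $|B|\ge N_{k_0}$. With probability tending to one as $k_0\to\infty$, we have $|S_k|\ge N_k$ for all $k\ge k_0$. By (5.2), almost surely
$$\tau^n\le O(1)+\sum_{k\ge0:\,N_k<n}a(\lambda^k).$$
This sum satisfies (5.5) with $\kappa=2$, and we conclude as in Section 5. ∎

## 8. Some examples

In these examples $G$ is a high-dimensional lattice and $F=p_c+(1-p_c)H$, where $H$ is a distribution function on $(0,\infty)$.

**Example 8.1 (Bernoulli weights).** Let the positive weights equal $1$. Then $T(0,x)$ is the least number of closed edges on a path from $0$ to $x$ in critical percolation. Here $a\equiv1$, so
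$$T(0,x)-\frac{2\log\log|x|}{\log\kappa}$$
is tight. The constant $2/\log\kappa$ equals $2/\log2$ for all $d\ge8$, but $2/\log(3/2)$ for $d=7$. Thus dimension seven has mean-field critical exponents, yet its passage times differ at leading order from those in higher dimensions.

**Example 8.2 (Explosive in high dimensions but not in the plane).** Let $H(t)=\exp(-t^{-\beta})$ with $\beta>0$, so that $a(u)=u^{-1/\beta}$. By Theorem 2.1 the process is explosive for every $\beta$. On $\mathbb Z^2$, the criterion of [17] shows that it is explosive only for $\beta<1$.

**Example 8.3 (The boundary case).** Let $H(t)=\exp(-\exp(t^{-\beta}))$ for small $t$. This is the boundary family for branching processes in [26, Section 8]. Here $a(u)=(\log u)^{-1/\beta}$ for large $u$. For $\beta<1$ the process is explosive and $T(0,x)$ converges in law. Otherwise, in probability,
$$T(0,x)\sim\frac{2}{\log\kappa}\times\begin{cases}\log\log\log|x|,&\beta=1,\\[2pt] \dfrac{\beta}{\beta-1}\,(\log\log|x|)^{1-1/\beta},&\beta>1.\end{cases}$$
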